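\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definitions}{Definitions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cR}{\ensuremath{(\mathcal R)}}
\newcommand{\cU}{\ensuremath{(\mathcal U)}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Kakutani rigidity]{Kakutani rigidity of $\Z^d$--actions by automorphisms of a torus}
\author{Claude}
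\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kakutani equivalence between mixing actions of $\Z^d$, $d\ge2$, by toral automorphisms is an affine isomorphism followed by a measurable shift along orbits. Thus two such actions are Kakutani equivalent only if they are algebraically isomorphic up to an automorphism of $\Z^d$. The same holds for integrable orbit equivalences and for integrable time changes of the suspensions. The actions need not be hyperbolic, irreducible or diagonalizable, and the mixing assumption can be weakened. This extends the isomorphism rigidity theorem of A.~Katok, S.~Katok and K.~Schmidt and answers, for these actions, a question of Kanigowski, Kunde, Vinhage and Wei.
\end{abstract}

\maketitle

\section{Introduction; description of results}

An ergodic automorphism of a torus is Bernoulli, so its measurable structure remembers only its entropy. Commuting automorphisms behave differently. Building on the work of Katok and Spatzier on invariant measures \cite{KS}, A.~Katok, S.~Katok and Schmidt \cite{KKS} proved that a measurable conjugacy between $\Z^d$--actions by toral automorphisms is affine as soon as one of the actions is mixing on a subgroup of rank two. This is their condition \cR. Joinings of such actions were studied in \cite{KaK,KaS}, and Einsiedler and Lindenstrauss \cite{EL} classified disjointness and measurable factors for actions on tori and solenoids without virtually cyclic factors. For isomorphism rigidity on other compact abelian groups see \cite{KiS,Bh}.

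All these results concern maps and joinings which respect the parametrization of the orbits. If the parametrization is forgotten altogether, nothing survives, because all free ergodic probability preserving actions of $\Z^d$ are orbit equivalent \cite{OW}. The classical intermediate notion is \emph{Kakutani equivalence}, in which the orbits may be reparametrized with linearly controlled distortion. See \cite{ORW} for $d=1$ and \cite{K,FN,dJR} for $d\ge2$. This relation is usually far coarser than isomorphism. For $d=1$ all ergodic toral automorphisms fall into one class. For $d\ge2$ even bounded orbit equivalence, which implies Kakutani equivalence \cite{A}, fails to preserve mixing \cite{FF}.

Lindenstrauss and Wei \cite{LW} found that Kakutani equivalence is nevertheless rigid for unipotent flows on quotients of semisimple groups, apart from the loosely Kronecker ones. Kanigowski, Kunde, Vinhage and Wei, who began the study of higher rank unipotent actions from this point of view, ask in \cite[\S1.2]{KKVW} whether the isomorphism rigidity of \cite{KKS} persists for Kakutani equivalence.

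We show that it does. Our main result, Theorem~\ref{t:main}, has the following consequence.

\medskip
\emph{Let $\al$ and $\be$ be mixing actions of $\Z^d$, $d\ge2$, by automorphisms of tori $X$ and $Y$. Every Kakutani equivalence from $\al$ to $\be$ is given almost everywhere by
\[
\ph(x)=\be^{b(x)}(Hx+y_0),
\]
where $b$ is a measurable $\Z^d$--valued function, $y_0$ is a fixed point of $\be$, and $H:X\to Y$ is a group isomorphism with $H\al^n=\be^{Ln}H$ for some $L\in GL(d,\Z)$.}
\medskip

The theorem itself is more general in three ways.
\begin{itemize}
\item[(i)] The reparametrization need only obey a linear upper bound on some set of positive measure. This includes orbit equivalences for which one of the two cocycles is integrable.
\item[(ii)] The map $\ph$ may be countable-to-one. Then $H$ has finite kernel and $L$ is a nonsingular integer matrix.
\item[(iii)] The action $\al$ may be any faithful action satisfying \cR. The action $\be$ may be any faithful action none of whose elements induces a nontrivial unipotent map on an algebraic factor. We call this last condition \cU. It holds for all mixing actions and all diagonalizable actions.
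\end{itemize}
We do not know whether \cU\ can be removed. The isomorphism theorem of \cite{KKS} is contained in Theorem~\ref{t:main}: one restricts the conjugacy to a mixing subgroup of rank two. We do not give a new proof of that theorem. We show that the reparametrization can be undone, and then apply \cite{KKS}.

The main obstacle is that the graph of $\ph$ is not invariant under a linear action on $X\times Y$, so theorems on invariant measures do not apply to it. The proof has three steps. In Section~\ref{s:sync} we show that if two typical nearby points lie on a stable leaf, and their images lie on a local stable leaf after a time shift, then no shift is needed. In Section~\ref{s:pairs} we find pairs of typical points on the graph of $\ph$ whose difference lies in a single coarse Lyapunov direction. In Section~\ref{s:rigidity} we move such a pair along the corresponding Weyl chamber wall until it returns near its initial position. Any drift of the reparametrization away from the wall would make the two images collapse, which is impossible. Section~\ref{s:examples} contains examples.

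The use of a wall, along which the action is isometric on a Lyapunov direction, comes from \cite{KS}. Proposition~\ref{p:pairs} is a substitute for the nontriviality of leafwise measures, which is derived from entropy in \cite{KS,EL}. The counting of reparametrizations in Sections~\ref{s:sync} and~\ref{s:pairs} is in the tradition of \cite{ORW}, and the passage from tight cocycles to coboundaries goes back to Schmidt and Moore (see \cite{MS}).

\section{Preliminaries}

\subsection{Higher rank actions}
Throughout, $d\ge2$, and $\al$, $\be$ are actions of $\Z^d$ by automorphisms of $X=\T^p$ and $Y=\T^q$. We identify an automorphism with its matrix and write $\la$ for Haar measure on any torus. The $\ell^1$--norm on $\R^d$ is $|\cdot|$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector, or the distance to $0$ of a point of a torus. Characters are written as integer row vectors. Recall that an action is ergodic if and only if no nonzero character has a finite orbit. In that case its restrictions to subgroups of finite index are ergodic.

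We use two conditions, the first of which is taken from \cite{KKS}.

\medskip
\cR: \emph{There is a subgroup $\Sigma\cong\Z^2$ of $\Z^d$ whose nonzero elements all act ergodically.}

\smallskip
\cU: \emph{If an element of $\Z^d$ acts unipotently on the quotient by an invariant subtorus \textup(possibly $\{0\}$\textup), then it acts trivially on that quotient.}
\medskip

Under \cR\ the restriction of the action to $\Sigma$ is mixing, so all Cartesian powers of the action are ergodic. A mixing action is faithful and satisfies both conditions. Condition \cU\ also holds for actions which are diagonalizable over $\C$, and it passes to quotients.

The only rigidity result that we quote is the following. The underlying theorem on invariant measures is proved in full generality in \cite{EL}.

\begin{theorem}[{\cite[Theorem 5.6]{KKS}}]\label{t:KKS}
Suppose that $\al$ satisfies \cR. Let $f:X\to Y$ be measurable, with $f_*\la=\la$ and $f\circ\al^n=\be^n\circ f$ a.e.\ for all $n$. Then $f$ agrees a.e.\ with a surjective continuous homomorphism followed by a translation.
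\end{theorem}

An \emph{eigencharacter} of $\be$ is a homomorphism $\sigma:\Z^d\to\C^\times$ such that $\be^me=\sigma(m)e$ for some nonzero $e\in\C^q$ and all $m$. There are at most $q$ of them. They are permuted by Galois conjugation, and the transposed action has the same eigencharacters. The functions $\psi=\log|\sigma|$, extended linearly to $\R^d$, are the \emph{Lyapunov exponents} of $\be$. There is an invariant splitting $\R^q=\bigoplus_\psi W_\psi$ such that
\begin{equation}\label{e:lyap}
C^{-1}(1+|m|)^{-q}e^{\psi(m)}\|w\|\le\|\be^mw\|\le C(1+|m|)^{q}e^{\psi(m)}\|w\|
\end{equation}
for $w\in W_\psi$, and $\sum_\psi(\dim W_\psi)\psi=0$. We write $w_\psi$ for the components of a vector $w$. The exponents of $\al$ are denoted by $\chi$, and the splitting by $\R^p=\bigoplus_\chi V_\chi$. The zero exponent is allowed.

\begin{lemma}\label{l:kron}
\textup{(a)} If the exponents of an action do not span $(\R^d)^*$, then some nonzero element of $\Z^d$ acts unipotently.

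\textup{(b)} Let $\be$ be ergodic and satisfy \cU. There is $\kappa>0$ such that, whenever $\be^m\ne\Id$, some eigencharacter $\sigma$ with nonzero exponent satisfies $\kappa\le|1-\sigma(m)|\le2$.
\end{lemma}

\begin{proof}
Only finitely many monic integer polynomials of a given degree have all their roots in a given disc. Hence the homomorphism $m\mapsto(\psi(m))_\psi$ has discrete image. In case (a) this image has rank less than $d$, so the kernel is nontrivial. By Kronecker's theorem a nonzero element of the kernel has a nonzero multiple which acts unipotently.

For (b), suppose first that $\be^m$ has an eigenvalue off the unit circle. By discreteness, and since $|\det\be^m|=1$, it has an eigenvalue of modulus at most $1-\kappa$, with $\kappa>0$ independent of $m$. Otherwise all its eigenvalues are roots of unity of degree at most $q$, and by \cU\ one of them, $\sigma(m)$, is different from $1$. There are finitely many such roots of unity, so it suffices to see that some Galois conjugate of $\sigma$ has nonzero exponent. If none did, $\sigma$ would have finite order by Kronecker's theorem. Its kernel would then fix a nonzero complex row vector, hence a nonzero character, contrary to ergodicity.
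\end{proof}

\subsection{Orbit maps and Kakutani equivalence}
From now on $\al$ and $\be$ are faithful, hence essentially free, and $\al$ is ergodic.

\begin{definitions}
An \emph{orbit map} is a Borel map $\ph$ from an invariant conull Borel subset of $X$ to $Y$ which sends each $\al$--orbit into a $\be$--orbit and satisfies $\ph_*\la\ll\la$. Its \emph{cocycle} $c:\Z^d\times X\to\Z^d$ is determined a.e.\ by
\begin{equation}\label{e:coc}
\ph(\al^nx)=\be^{c(n,x)}\ph(x),
\end{equation}
and satisfies $c(n+g,x)=c(n,\al^gx)+c(g,x)$.

The map $\ph$ is \emph{tame} if there are a set $A$ of positive measure and a constant $C$ such that $|c(n,x)|\le C|n|$ whenever $x\in A$ and $\al^nx\in A$. It is \emph{injective on orbits} if it sends distinct orbits into distinct orbits. In that case it is countable-to-one.

Orbit maps $\ph$ and $\ph'$ are \emph{equivalent} if $\ph'(x)=\be^{b(x)}\ph(x)$ a.e.\ for a measurable $b:X\to\Z^d$. The cocycle of $\ph'$ is then $c(n,x)+b(\al^nx)-b(x)$.
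\end{definitions}

A stable orbit equivalence is a measure class preserving bijection between sets $A\subset X$ and $A'\subset Y$ of positive measure which identifies the restrictions of the two orbit relations. By first moving each point into $A$ along its orbit, one extends it to an orbit map which is injective on orbits. In the description of del Junco and Rudolph \cite{dJR} (see also \cite{A}), it is a \emph{Kakutani equivalence} if for some $M\in GL(d,\R)$ and every $\ep>0$ one has $|c(n,x)-Mn|\le\ep|n|$ whenever $|n|\ge N_\ep$ and $x,\al^nx\in A_\ep$. Here $A_\ep\subset A$ has relative measure at least $1-\ep$. Removing a small set takes care of the finitely many $n$ with $|n|<N_\ep$, so every Kakutani equivalence is tame. Tameness is all that we shall use.

The next lemma is a standard maximal function estimate; compare \cite[Theorem B]{A}.

\begin{lemma}\label{l:int}
If $c(n,\cdot)$ is integrable for every $n$, then $\ph$ is tame.
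\end{lemma}

\begin{proof}
Put $f=\sum_{|n|=1}|c(n,\cdot)|$ and $Q_k=\{-k,\dots,k\}^d$. Let $f^*(x)$ be the supremum over $k\ge0$ of the averages of $f(\al^nx)$ over $n\in Q_k$. By Wiener's maximal ergodic theorem $f^*<\infty$ a.e. By the discrete Poincar\'e inequality, the mean oscillation of $c(\cdot,x)$ on $Q_k$ is at most $Ckf^*(x)$. Summing over dyadic scales, we see that for $k$ a power of $2$ the mean of $c(\cdot,x)$ over $n+Q_k$ is within $C'kf^*(\al^nx)$ of $c(n,x)$. For $n\neq0$ take $|n|\le k<2|n|$. Comparing the means over $Q_k$ and $n+Q_k$ with the mean over $Q_{2k}$ gives
\[
|c(n,x)|\le C''|n|\bigl(f^*(x)+f^*(\al^nx)\bigr).
\]
Take for $A$ a set of positive measure on which $f^*$ is bounded.
\end{proof}

\subsection{Reduction to a bounded cocycle}

\begin{prop}\label{p:normal}
Let $\ph$ be a tame countable-to-one orbit map. Then $\be$ is ergodic, and $\ph$ is equivalent to a countable-to-one orbit map whose cocycle satisfies, for a.e.\ $x$,
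\begin{equation}\label{e:normal}
|c(n,x)|\le\Lambda|n|\ \text{ for all }n,\qquad c(n,x)=Ln+o(|n|)\ \text{ as }|n|\to\infty,
\end{equation}
with constants $\Lambda\ge1$ and $L\in GL(d,\R)$.
\end{prop}

\begin{proof}
If $\be$ were not ergodic, it would preserve a nonconstant trigonometric polynomial $P$. Then $P\circ\ph$ would be constant a.e., although the level sets of $P$ are null.

For the first bound we use McShane's Lipschitz extension formula. Take $A$ and an integer $C$ as in the definition of tameness. For each coordinate $c_i$ of $c$ put
\[
F_i(n,x)=\min\{c_i(g,x)+C|g-n|:\ \al^gx\in A\}.
\]
For a.e.\ $x$ the set of such $g$ is nonempty, and $c_i(\cdot,x)$ is $C$--Lipschitz on it. So the minimum is a finite integer and is $C$--Lipschitz in $n$. With $b_i=F_i(0,\cdot)$ we have
\[
c_i(n,x)+b_i(\al^nx)-b_i(x)=F_i(n,x)-F_i(0,x).
\]
We replace $\ph$ by the countable-to-one map $\be^{b(x)}\ph(x)$ and take $\Lambda=dC$.

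The map $Ln=\int c(n,x)\,d\la$ is additive. For $g\in\Z^d$ the Birkhoff limit of $c(kg,x)/k$ is $\al$--invariant, because $|c(kg,\al^nx)-c(kg,x)|\le2\Lambda|n|$. Hence it equals $Lg$. For every $\ep>0$ there is a finite set of vectors $g$ such that each large $n$ lies within $\ep|n|$ of a positive integer multiple of one of them. As $c(\cdot,x)$ is $\Lambda$--Lipschitz, the second part of \eqref{e:normal} follows.

By the Lusin--Novikov theorem the domain of $\ph$ is a countable disjoint union of Borel sets on each of which $\ph$ is injective. Let $B$ be one of positive measure. For a.e.\ $x$ the map $c(\cdot,x)$ is injective on $\{n:\al^nx\in B\}$, a set of positive density. If $L$ were singular, $c(\cdot,x)$ would take only $o(N^d)$ values on $\{|n|\le N\}$. So $L$ is invertible.
\end{proof}

\noindent\textbf{Standing assumptions.} In Sections \ref{s:sync}, \ref{s:pairs} and \ref{ss:cocycle}, $\al$ satisfies \cR, $\be$ satisfies \cU, both are faithful, and $\ph$ is a countable-to-one orbit map satisfying \eqref{e:normal}. All subsets of $X$ on which $\ph$ is evaluated are taken inside an invariant conull Borel set where \eqref{e:coc}, \eqref{e:normal} and the cocycle identity hold. By Lemma~\ref{l:kron}(a) the exponents of $\be$ span $(\R^d)^*$.

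\section{Synchronization along stable leaves}\label{s:sync}

\subsection{Lacunary characters}
Let $e\in\C^q$ and $Q\ge10$. Call a finite family of characters $\gamma_j$ \emph{$(e,Q)$--lacunary} if the numbers $|\gamma_je|$ are nonzero and any two of them differ by a factor of at least $Q$. The following is the usual Riesz product estimate.

\begin{lemma}\label{l:riesz}
If $\gamma_1,\dots,\gamma_k$ is $(e,Q)$--lacunary, then
\[
\la\{y:\ \|\gamma_jy\|\le1/Q\text{ for all }j\}\le(10/Q)^k.
\]
\end{lemma}

\begin{proof}
Let $M=\lfloor Q/2\rfloor$. There is no nontrivial relation $\sum l_j\gamma_j=0$ with integers $|l_j|<M$. Indeed, apply it to $e$. Since $(M-1)/(Q-1)<1$, the nonzero term with the largest $|\gamma_je|$ exceeds the sum of the others. So the Fej\'er kernel $P(\theta)=\sum_{|l|<M}(1-|l|/M)e^{2\pi il\theta}$ satisfies $\int\prod_jP(\gamma_jy)\,d\la(y)=1$. Now use that $P\ge0$, and that $P(\theta)\ge4M/\pi^2\ge Q/10$ for $|\theta|\le1/Q$.
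\end{proof}

\subsection{Absence of time shifts}
Let $\bar Y$ be the quotient of $Y$ by a proper invariant subtorus, and let $\bar\ph:X\to\bar Y$ be the map induced by $\ph$. The action on $\bar Y$ is again denoted by $\be$. Its exponents are among those of the action on $Y$. Fix $t\in\Z^d$ with $\psi(Lt)\ne0$ for every nonzero exponent $\psi$ of $\be$. Let $V^-$ be the sum of the $V_\chi$ with $\chi(t)<0$. Let $\bar W^-\subset\Lie(\bar Y)$ be the image of the sum of the $W_\psi$ with $\psi(Lt)<0$.

\begin{prop}\label{p:sync}
For every $\ep>0$ there are a Borel set $K\subset X$ with $\la(K)>1-\ep$ and a number $\delta>0$ with the following property. Suppose that $x$ and $x'=x+v$ lie in $K$ and that
\[
\be^m\bar\ph(x')=\bar\ph(x)+w,
\]
where $m\in\Z^d$, $v\in V^-$, $w\in\bar W^-$ and $\|v\|,\|w\|<\delta$. Then $\bar\ph(x')=\bar\ph(x)+w$.
\end{prop}

\begin{proof}
We identify $\bar Y$ with a standard torus. In this proof all matrices $\be^m$ and all eigencharacters refer to the action on $\bar Y$. This action is ergodic and satisfies \cU, so Lemma~\ref{l:kron}(b) provides a constant $\kappa$. For each eigencharacter $\sigma$ fix an eigenvector $e_\sigma$ and a character $\xi_\sigma$ with $\xi_\sigma e_\sigma\ne0$. Let $\tau$ be the minimum of $|\psi(Lt)|$ over the nonzero exponents, and put $\ep'=\ep/6$.

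By the theorems of Egorov and Lusin there are $R_0$ and a compact set $A$ with $\la(A)>1-\ep'$, on which $\bar\ph$ is continuous, such that
\begin{equation}\label{e:egorov}
|\psi(c(kt,x))-k\psi(Lt)|\le\tau k/2\qquad\text{for }x\in A,\ k\ge R_0\text{ and all }\psi.
\end{equation}

\emph{Step 1: exceptional sets.} For an integer $R\ge R_0$ put $Q=\frac12\kappa e^{\tau R/2}$. We take $R$ so large that $Q\ge10$. For $J\ge1$ consider all data consisting of
\begin{itemize}
\item sequences $(a_j)_{0\le j<J}$ and $(a'_j)_{0\le j<J}$ in $\Z^d$ with $a_0=0$, $|a'_0|\le2^J$, and all increments of norm at most $\Lambda R|t|$;
\item an eigencharacter $\sigma$ and a set $S\subset\{0,\dots,J-1\}$ with at least $J/(2q)$ elements, such that the characters $\gamma_j=\xi_\sigma(\be^{a_j}-\be^{a'_j})$, $j\in S$, are $(e_\sigma,Q)$--lacunary.
\end{itemize}
Let $Z_J\subset\bar Y$ be the union, over all such data, of the sets $\{y:\|\gamma_jy\|\le1/Q\text{ for all }j\in S\}$. By Lemma~\ref{l:riesz},
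\[
\la(Z_J)\le 5^{dJ}\,(2\Lambda R|t|+1)^{2dJ}\,q\,2^J\,(10/Q)^{J/(2q)}.
\]
Since $Q$ grows exponentially with $R$, we can fix $R$ so that $\la(Z_J)\le2^{-J}$ for all $J\ge1$. By the Borel--Cantelli lemma and $\bar\ph_*\la\ll\la$, there is $J_0\geq1$ such that
\[
A_1=\{x:\ \bar\ph(x)\notin Z_J\text{ for all }J\ge J_0\}
\]
has measure greater than $1-\ep'$.

\emph{Step 2: the set $K$.} Put $T=\al^{Rt}$. Let $A_2$ be the set of $x$ such that, for every $J\ge1$, at most $J/4$ of the points $x,Tx,\dots,T^{J-1}x$ lie outside $A$. Then $A_2\subset A$, and $\la(A_2)>1-4\ep'$ by the maximal ergodic theorem.

For $m\ne0$ put $J(m)=\max(J_0,\lceil\log_2|m|\rceil)$. The set
\[
\mathcal M=\{m:\ \be^m\ne\Id,\ |m|\le2\Lambda R|t|J(m)\}
\]
is finite. For $m\in\mathcal M$ the fixed points of $\be^m$ form a null set. So for some $\eta>0$ the set
\[
A_3=\{x:\ \|\be^m\bar\ph(x)-\bar\ph(x)\|>\eta\text{ for all }m\in\mathcal M\}
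\]
has measure greater than $1-\ep'$. We may assume that $\eta\|\xi_\sigma\|\le1/Q$ for all $\sigma$. Put $K=A_1\cap A_2\cap A_3$.

\emph{Step 3: the number $\delta$.} Let $x,x',v,w,m$ be as in the statement, and put
\[
y=\bar\ph(x'),\qquad a_j=c(jRt,x'),\qquad a'_j=m+c(jRt,x).
\]
By \eqref{e:coc},
\[
(\be^{a_j}-\be^{a'_j})y=\bar\ph(T^jx')-\bar\ph(T^jx)-\be^{c(jRt,x)}w.
\]
By \eqref{e:lyap} and \eqref{e:egorov} we have $\|T^jv\|\le C\delta$ and $\|\be^{c(jRt,x)}w\|\le C\delta$ for all $j\ge0$, where $C$ does not depend on the points or on $\delta$. Call $j$ \emph{good} if both $T^jx$ and $T^jx'$ lie in $A$. Since $\bar\ph$ is uniformly continuous on $A$, we can choose $\delta$ so that
\begin{equation}\label{e:close}
\|(\be^{a_j}-\be^{a'_j})y\|\le\eta\qquad\text{for every good }j.
\end{equation}

\emph{Step 4: $\be^m=\Id$.} Suppose not. We may take $m$ to be of least norm among the elements giving the same matrix $\be^m$. The index $0$ is good, so \eqref{e:close} and $x'\in A_3$ show that $m\notin\mathcal M$. Thus $|m|>2\Lambda R|t|J$, where $J=J(m)$.

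It follows that $\be^{a'_j-a_j}\ne\Id$ for all $j<J$. Otherwise the shorter vector $c(jRt,x')-c(jRt,x)$ would give the same matrix as $m$. At least $J/2$ of the indices $j<J$ are good. By Lemma~\ref{l:kron}(b) there are an eigencharacter $\sigma$, with exponent $\psi\ne0$, and a set $S$ of at least $J/(2q)$ good indices $j<J$ such that $\kappa\le|1-\sigma(a'_j-a_j)|\le2$ for $j\in S$. The characters $\gamma_j=\xi_\sigma(\be^{a_j}-\be^{a'_j})$ therefore satisfy
\[
\kappa e^{\psi(a_j)}\le\frac{|\gamma_je_\sigma|}{|\xi_\sigma e_\sigma|}\le2e^{\psi(a_j)}\qquad(j\in S).
\]
For $j<j'$ in $S$ we have $a_{j'}-a_j=c((j'-j)Rt,T^jx')$ and $T^jx'\in A$. So $|\psi(a_{j'})-\psi(a_j)|\ge\tau R/2$ by \eqref{e:egorov}, and the family $(\gamma_j)_{j\in S}$ is $(e_\sigma,Q)$--lacunary. Now \eqref{e:close} gives $y\in Z_J$, which contradicts $x'\in A_1$.
\end{proof}

\section{Pairs on coarse Lyapunov leaves}\label{s:pairs}

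\subsection{A covering lemma}
Put $\Phi(x)=(x,\ph(x))\in X\times Y$ and $D(n,x)=\al^n\times\be^{c(n,x)}$. Then $\Phi(\al^nx)=D(n,x)\Phi(x)$, and $\|D(n,x)\|\le e^{\Lambda_1|n|}$ for a constant $\Lambda_1\ge1$. Given a subspace $F\subset\R^{p+q}$, we call a set $K\subset X$ \emph{$(F,\delta)$--free} if no two points of $\Phi(K)$ differ by a nonzero vector of $F$ of norm at most $\delta$. For $F_0=\{0\}\times\R^q$ and $\delta<1/2$, every set is $(F_0,\delta)$--free.

\begin{lemma}\label{l:cover}
Let $t\in\Z^d\setminus\{0\}$ and $0<\theta<1$. There is $\ep=\ep(t,\theta)>0$ with the following property. Let $0<\delta<1/2$, and let $K$ be a compact $(F,\delta)$--free set with $\la(K)>1-\ep$ on which $\ph$ is continuous. Then there are $\eta>0$ and an integer $R\ge1$ such that, for each positive multiple $N$ of $R$, there is a family of at most $e^{\theta N}$ disjoint Borel sets, of total measure at least $1-\theta$, for which the following holds. If $x,x'$ belong to the same set of the family, $\Phi(x')=\Phi(x)+u$ with $\|u\|\le\delta$, and
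\[
\dist(D(kt,x)u,F)\le\eta\qquad\text{for }0\le k\le N,
\]
then $\|D(Nt,x)u\|\le\delta$.
\end{lemma}

\begin{proof}
Take $\ep=\theta^2/(2(p+q)\Lambda_1|t|)$. For $R$ to be chosen below, put $T=\al^{Rt}$, $J=N/R$ and $\rho=\delta e^{-\Lambda_1R|t|}$. Partition $X\times Y$ into at most $(C/\rho)^{p+q}$ cells of diameter at most $\rho$. The \emph{name} of $x$ consists of
\begin{itemize}
\item the values $c(Rt,T^jx)$ for $0\le j<J$;
\item the set $I(x)=\{0\le j<J:\ T^jx\notin K\}$;
\item the cells containing $\Phi(T^jx)$ for $j\in I(x)$.
\end{itemize}
By Markov's inequality the set where $\#I(x)\le\ep J/\theta$ has measure at least $1-\theta$. Our family is the partition of this set according to names. The logarithm of its cardinality is at most
\[
dJ\log(2\Lambda R|t|+1)+J\log2+(p+q)\frac{\ep J}{\theta}\Bigl(\Lambda_1R|t|+\log\frac C\delta\Bigr).
\]
This is $\theta RJ/2+O(J\log R)$, so we can fix $R$, independently of $J$, to make it at most $\theta N$.

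The set $\mathcal D$ of vectors of norm at most $\delta$ by which two points of $\Phi(K)$ differ is compact, and it meets $F$ only in $0$. So there is $\eta>0$ such that every vector of $\mathcal D$ within distance $\eta$ of $F$ has norm at most $\rho$.

Let $x,x',u$ be as in the statement, and put $u_j=D(jRt,x)u$. The names agree, so $c(jRt,x)=c(jRt,x')$ and $\Phi(T^jx')=\Phi(T^jx)+u_j$ for $0\le j\le J$. Suppose that $j<J$ and $\|u_j\|\le\delta$. If $j\notin I(x)$, then $u_j\in\mathcal D$, and so $\|u_j\|\le\rho$. If $j\in I(x)$, the two points lie in one cell. Their distance equals $\|u_j\|$ because $\delta<1/2$, and again $\|u_j\|\le\rho$. In both cases $\|u_{j+1}\|\le\delta$, and the lemma follows by induction.
\end{proof}

Fix a set $X_1$ with $\la(X_1)>3/4$ on which the convergence in \eqref{e:normal} is uniform. For fixed $t$, \eqref{e:lyap} gives
\begin{equation}\label{e:growth}
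\|\be^{c(kt,x)}w_\psi\|=e^{k\psi(Lt)+o(N)}\|w_\psi\|\qquad(N\to\infty),
\end{equation}
uniformly in $x\in X_1$, $0\le k\le N$ and $w\in\R^q$.

\begin{corollary}\label{c:span}
The exponents of $\al$ span $(\R^d)^*$.
\end{corollary}

\begin{proof}
Otherwise, by Lemma~\ref{l:kron}(a), $\al^t$ is unipotent for some $t\ne0$. The exponents of $\be$ span and have weighted sum zero, so $\psi(Lt)>0$ for some $\psi$. Choose $\theta<1/4$ with $(p+1)\theta<\psi(Lt)$. Apply Lemma~\ref{l:cover} with $F=F_0$, $\delta=1/4$ and a set $K$ given by Lusin's theorem. Intersect the resulting sets with $X_1$, and subdivide them so that on each piece $x$ varies by at most $e^{-\theta N}$ and $\ph(x)$ by at most $1/8$. This gives $O(e^{(p+1)\theta N})$ pieces of total measure at least $1/2$.

Let $x,x'$ lie in one piece, and let $(v,w)$ be the shortest vector from $\Phi(x)$ to $\Phi(x')$. Since $\|\al^{kt}\|$ grows polynomially, the lemma applies to $(v,w)$ when $N$ is large. With \eqref{e:growth} it yields $\|w_\psi\|\le e^{-N\psi(Lt)+o(N)}$. So the image of each piece under $\ph$ lies in a set of measure at most $e^{-N\psi(Lt)+o(N)}$. Thus subsets of $Y$ of arbitrarily small measure have preimages of measure at least $1/2$, which contradicts $\ph_*\la\ll\la$.
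\end{proof}

\subsection{Existence of pairs}\label{ss:pairs}
Let $\zeta$ be an eigencharacter of $\al$ with exponent $\chi\ne0$. There is an invariant subspace $E\subset V_\chi$, isomorphic to $\R$ or to $\C$, on which $\al^n$ acts as multiplication by $\zeta(n)$. Let $\Psi$ be the set of exponents $\psi$ of $\be$ for which $\psi\circ L$ is a positive multiple of $\chi$, and put $W=\bigoplus_{\psi\in\Psi}W_\psi$.

\begin{prop}\label{p:pairs}
There is $\ep_0>0$ such that, for every $\delta>0$, no Borel set of measure greater than $1-\ep_0$ is $(E\times W,\delta)$--free.
\end{prop}

\begin{proof}
Choose $t_*\in\Z^d$ with $a=\chi(t_*)>0$. For each nonzero exponent $\psi\notin\Psi$ the open cone $\{\chi<0,\ \psi\circ L>0\}$ is nonempty. So we can choose $t_\psi\in\Z^d$ with
\[
\chi(t_\psi)<0,\qquad\psi(Lt_\psi)\ge|\psi(Lt_*)|+1.
\]
We have chosen at most $q+1$ vectors. Fix $\theta>0$ with $(q+1)\theta<1/4$ and $(2q+1)\theta<a/4$. Let $\ep_0$ be the least of the numbers $\ep(t,\theta)$ for these vectors.

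Suppose that $K$ is $(E\times W,\delta)$--free and $\la(K)>1-\ep_0$. We may assume that $\delta<1/2$, that $K$ is compact, and that $\ph$ is continuous on $K$. Apply Lemma~\ref{l:cover} to $t_*$ with $F=E\times W$, and to each $t_\psi$ with $F=F_0$. Let $N$ tend to infinity through common multiples of the resulting integers $R$. Take the common refinement of the resulting families, intersect it with $X_1$, and subdivide so that $\ph$ varies by at most $e^{-\theta N}$ on each piece. We obtain $O(e^{(2q+1)\theta N})$ pieces, whose union $G$ has measure at least $1/2$.

Fix a unit vector $v_*\in E$. By averaging over $z\in X$ we find a point $z$ for which at least half of the points
\[
z+ie^{-aN/2}v_*,\qquad i\in\Z,\quad0\le i\le e^{aN/4},
\]
lie in $G$. For large $N$ two of them, $x$ and $x'$, lie in the same piece. Then $\Phi(x')=\Phi(x)+u$ with $u=(v,w)$, where
\[
v\in E,\qquad e^{-aN/2}\le\|v\|\le e^{-aN/4},\qquad\|w\|\le e^{-\theta N}.
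\]
In particular $\|u\|\le\delta$ for large $N$.

Let $\psi\notin\Psi$ be nonzero. Since $\chi(t_\psi)<0$, we have
\[
\dist(D(kt_\psi,x)u,F_0)=\|\al^{kt_\psi}v\|\le Ce^{-aN/4}\qquad(k\ge0).
\]
For large $N$ the lemma gives $\|\be^{c(Nt_\psi,x)}w\|\le\delta$. By \eqref{e:growth}, $\|w_\psi\|\le e^{-N\psi(Lt_\psi)+o(N)}$, and therefore
\[
\|\be^{c(kt_*,x)}w_\psi\|\le e^{-N+o(N)}\qquad(0\le k\le N).
\]
For $\psi=0$ the left-hand side is at most $e^{-\theta N+o(N)}$, directly by \eqref{e:growth}. Hence the distance from $D(kt_*,x)u$ to $E\times W$ tends to $0$ uniformly in $0\le k\le N$. The lemma, now applied to $t_*$, gives $\|\al^{Nt_*}v\|\le\delta$. But $\|\al^{Nt_*}v\|\ge C^{-1}e^{aN/2}$, a contradiction for large $N$.
\end{proof}

\section{Rigidity of orbit maps, Kakutani equivalences, and time changes}\label{s:rigidity}

\subsection{The cocycle}\label{ss:cocycle}

\begin{prop}\label{p:cob}
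Let $\chi$ be a nonzero exponent of $\al$, and put $s(n,x)=\chi(L^{-1}c(n,x))$. There is a measurable function $h:X\to\R$ such that, for each $n$, the function $s(n,x)-h(\al^nx)+h(x)$ is constant a.e.
\end{prop}

\begin{proof}
Let $\zeta$, $E$, $\Psi$ and $W$ be as in Section~\ref{ss:pairs}, and let $\Sigma$ be as in \cR. The strip $\{n\in\Sigma:|\chi(n)|\le1\}$ is infinite, and $\zeta$ maps it into a compact subset of $\C^\times$. Taking differences of suitable elements, we find $n_k\in\Sigma$ with
\[
|n_k|\to\infty,\qquad\zeta(n_k)\to1.
\]

\emph{Step 1: a limit measure.} Let $\nu_k$ be the distribution of $(x,\al^{n_k}x,s(n_k,x))$ on $X\times X\times[-\infty,\infty]$. After passing to a subsequence, $\nu_k$ converges weakly to a probability measure $\nu$. Since $\al$ is mixing on $\Sigma$, the projection of $\nu$ to $X\times X$ is $\la\times\la$. The first two marginals of every $\nu_k$ equal $\la$. Hence the convergence also holds for test functions $f(x)f'(x')\omega(r)$ with $f,f'$ bounded Borel and $\omega$ continuous.

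By the cocycle identity each $\nu_k$ is invariant under the maps
\[
S_g(x,x',r)=\bigl(\al^gx,\ \al^gx',\ r+s(g,x')-s(g,x)\bigr),\qquad g\in\Z^d.
\]
So is $\nu$, because $s(g,\cdot)$ agrees with a continuous function outside a set of arbitrarily small measure. The restriction of $\nu$ to $X\times X\times\{-\infty\}$ is therefore an $(\al\times\al)$--invariant measure dominated by $\la\times\la$. By ergodicity it equals $\varrho\,(\la\times\la)$ for a constant $\varrho\ge0$. In Steps 2--4 we assume that $\varrho>0$ and reach a contradiction.

\emph{Step 2: choice of a pair.} Choose invariant subtori $0=Y_0\subset Y_1\subset\dots\subset Y_l=Y$ such that the action on each $\Lie(Y_i/Y_{i-1})$ is irreducible over $\Q$, and hence diagonalizable over $\C$. Choose $t\in\Z^d$ with $\chi(t)<0$ and $\psi(Lt)\ne0$ for all nonzero $\psi$. For this $t$ we have $E\subset V^-$, and in every quotient the image of $W$ lies in $\bar W^-$.

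Apply Proposition~\ref{p:sync} to each of the quotients $Y/Y_{i-1}$. Together with the theorems of Lusin and Lusin--Novikov, it provides a compact set $K$ with $\la(K)>1-\ep_0$ and a number $0<\delta<1/2$ such that:
\begin{itemize}
\item[(a)] the conclusion of Proposition~\ref{p:sync} holds for $K$, $\delta$ and each $Y/Y_{i-1}$;
\item[(b)] $\ph$ is continuous on $K$, and takes distinct values at distinct points of $K$ whose distance is less than $\delta$;
\item[(c)] a vector of $\R^q\setminus\Lie(Y_{i-1})$ of norm less than $\delta$ defines a nonzero point of $Y/Y_{i-1}$.
\end{itemize}
For (b) one takes $K$ inside a finite disjoint union of compact sets on each of which $\ph$ is injective.

Let $\mathcal B$ be the family of balls in $X$ with rational centre and radius. For each integer $j\ge1$ choose a continuous $\omega_j:[-\infty,\infty]\to[0,1]$ which equals $1$ at $-\infty$ and vanishes on $[-j,\infty]$. For $B\in\mathcal B$ and $j\geq1$ consider the two sequences of functions of $x$
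\begin{equation}\label{e:seq}
\omega_j(s(n_k,x))\,1_{B\cap K}(\al^{n_k}x),\qquad\qquad1_{B\setminus K}(\al^{n_k}x).
\end{equation}
By Step 1 they converge weakly in $L^2(\la)$ as $k\to\infty$. The limit of the first is a.e.\ at least $\varrho\la(B\cap K)$. The limit of the second is the constant $\la(B\setminus K)$.

We pass to a further subsequence along which the Ces\`aro averages of all these sequences converge a.e.\ to the weak limits. This is the Banach--Saks argument. Subtract the limits and enumerate the resulting sequences as $(f_k^{(i)})_k$. Choose the subsequence so that $|\langle f^{(i)}_k,f^{(i)}_{k'}\rangle|\le2^{-k}$ for $i,k'<k$. For fixed $i$ the average of the first $M$ terms then has squared norm $O(1/M)$. It tends to $0$ a.e.\ when $M$ runs through the squares, and by boundedness when $M$ runs through all integers.

Let $K'$ be a Borel subset of full measure in $K$, consisting of Lebesgue density points of $K$ at which all these averages converge to limits with the stated properties. Proposition~\ref{p:pairs} gives $x,x'\in K'$ with
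\[
x'=x+v,\qquad\ph(x')=\ph(x)+w,\qquad v\in E,\quad w\in W,\quad0<\|(v,w)\|<\delta.
\]
Necessarily $v\ne0$, and so $w\ne0$ by (b).

\emph{Step 3: the pair returns.} Fix $j\ge1$. For small $r>0$ choose $B,B'\in\mathcal B$ with
\[
B(x,r)\subset B\subset B(x,2r),\qquad B(x',3r)\subset B'\subset B(x',4r).
\]
Since $x$ and $x'$ are density points and $\varrho>0$, we can take $r<1/j$ so small that $\varrho\la(B\cap K)>\la(B'\setminus K)$. By \eqref{e:seq}, the indices $k$ with $s(n_k,x)<-j$ and $\al^{n_k}x\in B\cap K$ have lower density at least $\varrho\la(B\cap K)$. All but finitely many of them satisfy $\al^{n_k}x'\in B'$, because $\al^{n_k}v\to v$. The indices with $\al^{n_k}x'\in B'\setminus K$ have the smaller density $\la(B'\setminus K)$. So for infinitely many $k$ we have
\[
s(n_k,x)<-j,\qquad\al^{n_k}x\in B\cap K,\qquad\al^{n_k}x'\in B'\cap K.
\]
Letting $j\to\infty$, we obtain a subsequence $(g_j)$ of $(n_k)$ such that $\al^{g_j}x,\al^{g_j}x'\in K$ and
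\begin{equation}\label{e:return}
\al^{g_j}x\to x,\qquad\al^{g_j}x'\to x',\qquad s(g_j,x)\to-\infty.
\end{equation}

\emph{Step 4: the images collapse.} Let $i\ge1$ be least with $w\in\Lie(Y_i)$. Put $\bar Y=Y/Y_{i-1}$, and let $\bar w$ be the image of $w$ in $\Lie(\bar Y)$. By (c), $\bar\ph(x')\ne\bar\ph(x)$.

The vector $\bar w$ lies both in $\Lie(Y_i/Y_{i-1})$ and in the image of $W$. So it is a sum of complex eigenvectors whose exponents belong to $\Psi$. These exponents are positive multiples of $\chi\circ L^{-1}$. By \eqref{e:return} the vectors $w_j=\be^{c(g_j,x)}\bar w\in\bar W^-$ therefore tend to $0$. With $m_j=c(g_j,x)-c(g_j,x')$, equation \eqref{e:coc} gives
\[
\be^{m_j}\bar\ph(\al^{g_j}x')=\bar\ph(\al^{g_j}x)+w_j.
\]
The points $\al^{g_j}x$ and $\al^{g_j}x'$ differ by $\al^{g_j}v\in V^-$, which has norm less than $\delta$ for large $j$. By (a),
\[
\bar\ph(\al^{g_j}x')=\bar\ph(\al^{g_j}x)+w_j
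\]
for large $j$. By \eqref{e:return} and the continuity of $\ph$ on $K$, this gives $\bar\ph(x')=\bar\ph(x)$ in the limit. This contradiction shows that $\varrho=0$.

\emph{Step 5: the transfer function.} The sequence $(-n_k)$ also lies in $\Sigma$ and satisfies $\zeta(-n_k)\to1$. Since $s(-n,\al^nx)=-s(n,x)$, its limit measure is the image of $\nu$ under $(x,x',r)\mapsto(x',x,-r)$. Steps 2--4, applied to this sequence, show that $\nu$ has no mass at $+\infty$ either.

Disintegrate $\nu$ over $\la\times\la$, and let $\mu(x,x')\in\R$ be the least median of the conditional measure. Invariance under $S_g$ means that
\begin{equation}\label{e:median}
\mu(\al^gx,\al^gx')=\mu(x,x')+s(g,x')-s(g,x)\qquad\text{a.e.}
\end{equation}
The function $\mu(x,x')+\mu(x',x'')-\mu(x,x'')$ is thus invariant under the ergodic action $\al\times\al\times\al$, and so it is constant a.e. Fix a typical $x''$ and put $h=-\mu(\cdot,x'')$. Then $\mu(x,x')=h(x')-h(x)+\mathrm{const}$ a.e. Substituting this into \eqref{e:median}, we find that $s(g,\cdot)-h\circ\al^g+h$ takes the same value at $x$ and at $x'$ for a.e.\ pair $(x,x')$.
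\end{proof}

\subsection{Orbit maps}
We can now prove the main result.

\begin{theorem}\label{t:main}
Let $\al$ and $\be$ be faithful actions of $\Z^d$, $d\ge2$, by automorphisms of tori $X$ and $Y$. Assume that $\al$ satisfies \cR\ and that $\be$ satisfies \cU. \textup(All this holds if both actions are mixing.\textup) Let $\ph$ be a tame countable-to-one orbit map. Then
\[
\ph(x)=\be^{b(x)}(Hx+y_0)\qquad\text{for a.e. }x,
\]
where $b:X\to\Z^d$ is measurable, $H:X\to Y$ is a continuous surjective homomorphism with finite kernel, and, for some nonsingular integer matrix $L$,
\[
H\al^n=\be^{Ln}H,\qquad\be^{Ln}y_0=y_0\qquad(n\in\Z^d).
\]
If $\ph$ is injective on orbits, then $H$ is an isomorphism and $L\in GL(d,\Z)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:normal} we may assume \eqref{e:normal}. By Corollary~\ref{c:span} the functionals $\chi\circ L^{-1}$ include a basis of $(\R^d)^*$. Applying Proposition~\ref{p:cob} to the members of this basis, we get a real matrix $M$ and a measurable $h:X\to\R^d$ with
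\[
c(n,x)=Mn+h(\al^nx)-h(x)\qquad\text{a.e.}
\]
Since $h(\al^{kn}x)/k\to0$ in measure, $M=L$. Since $c$ takes integer values, each function $e^{2\pi ih_j}$ is an eigenfunction of $\al$, with eigenvalue $n\mapsto e^{2\pi i(Ln)_j}$. The action $\al$ is weakly mixing, so these functions are constant and $L$ is an integer matrix. Thus $h$ differs by a constant from a function $b:X\to\Z^d$.

The map $f(x)=\be^{-b(x)}\ph(x)$ satisfies $f\circ\al^n=\be^{Ln}\circ f$ a.e. The measure $f_*\la$ is absolutely continuous and invariant under the action $n\mapsto\be^{Ln}$. This action is ergodic, because $\be$ is ergodic and $L\Z^d$ has finite index. Hence $f_*\la=\la$. By Theorem~\ref{t:KKS}, $f(x)=Hx+y_0$ a.e.\ with $H$ surjective, and equivariance gives the two stated identities. The kernel of $H$ is finite because $f$ is countable-to-one on a conull set.

Suppose that $\ph$ is injective on orbits. Then so is the affine map $f$, on an invariant conull set. If $z\in\ker H$, then $x+z$ lies in the orbit of $x$ for a.e.\ $x$. For $z\ne0$ each of the sets $\{x:\al^nx=x+z\}$ is null, so $\ker H=0$. Finally, let $m\in\Z^d$. The map $f^{-1}\be^mf$ preserves $\la$ and sends a.e.\ $x$ to a point $\al^nx$ of its own orbit. Then $\be^mf(x)=\be^{Ln}f(x)$, and $m=Ln$ because $\be$ is essentially free. So $L\Z^d=\Z^d$.
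\end{proof}

\subsection{Kakutani equivalence and time changes}
The suspension of $\al$ is the action of $\R^d$ by translations in the second coordinate on $\tilde X=(X\times\R^d)/\!\sim$, where $(x,\theta+n)\sim(\al^nx,\theta)$. We write it as $z\mapsto z+t$. By an \emph{integrable time change} between the suspensions of $\al$ and $\be$ we mean a measure class preserving Borel bijection $\Theta$ between invariant conull subsets of $\tilde X$ and $\tilde Y$ which maps orbits onto orbits and satisfies
\[
\Theta(z+t)=\Theta(z)+\rho(t,z),\qquad\rho(t,\cdot)\in L^1\ \text{ for every }t\in\R^d.
\]
The tempered time changes used to define Kakutani equivalence of $\R^d$--actions in \cite{KKVW} are of this kind, since they satisfy $|\rho(t,z)|\le C|t|$.

\begin{corollary}\label{c:equiv}
For $\al$ and $\be$ as in Theorem~\ref{t:main} the following are equivalent.
\begin{enumerate}
\item The actions $\al$ and $\be$ are Kakutani equivalent.
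\item There is an orbit equivalence from $\al$ to $\be$ with integrable cocycle.
\item There is an integrable time change from the suspension of $\al$ to that of $\be$.
\item There are a continuous group isomorphism $H:X\to Y$ and $L\in GL(d,\Z)$ with $H\al^n=\be^{Ln}H$ for all $n$.
\end{enumerate}
Moreover, every map as in \textup{(1)} or \textup{(2)} has the form given in Theorem~\ref{t:main}, with $H$ and $L$ as in \textup{(4)}. Every map as in \textup{(3)} differs by a measurable shift along orbits from a map $[x,\theta]\mapsto[Hx+y_0,L\theta]$.
\end{corollary}

\begin{proof}
Clearly (4) implies the other conditions. In cases (1) and (2) we have a tame orbit map which is injective on orbits (for (2), use Lemma~\ref{l:int}), and Theorem~\ref{t:main} applies.

In case (3), choose $\theta$ such that $x\mapsto\rho(n,[x,\theta])$ is integrable for all $n\in\Z^d$. Write $\Theta[x,\theta]=[\ph(x),r(x)]$ with $r(x)\in[0,1)^d$. An invariant null subset of $\tilde X$ meets the fibre over $\theta$ in a null set. Hence $\ph$ is defined a.e., and, since the saturation in $\tilde Y$ of a null subset of $Y$ is null, $\ph_*\la\ll\la$. Thus $\ph$ is an orbit map, and it is injective on orbits. Its cocycle
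\[
c(n,x)=\rho(n,[x,\theta])+r(x)-r(\al^nx)
\]
is integrable. Apply Lemma~\ref{l:int} and Theorem~\ref{t:main}.
\end{proof}

\subsection{Self-equivalences}
A \emph{Cartan action} is a mixing action of $\Z^{p-1}$ by automorphisms of $\T^p$, $p\ge3$. Such an action is irreducible and has finite index in its centralizer in $GL(p,\Z)$ \cite[Section 4]{KKS}.

\begin{corollary}
Up to shifts along orbits, a Cartan action has only finitely many Kakutani self-equivalences.
\end{corollary}

\begin{proof}
Each self-equivalence is equivalent to a map $Hx+y_0$, where $H$ normalizes $\al(\Z^{p-1})$ and $y_0$ belongs to the finite set of fixed points. Conjugation by $H$ is an automorphism of the number field $\Q[\al(\Z^{p-1})]$. Hence the centralizer, and with it $\al(\Z^{p-1})$, has finite index in the normalizer. Replacing $H$ by $\al^nH$ is a shift along orbits.
\end{proof}

\section{Examples}\label{s:examples}

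By Corollary~\ref{c:equiv}, every algebraic invariant of mixing actions which is unchanged by automorphisms of $\Z^d$ is an invariant of Kakutani equivalence. This applies to the dimension of the torus, to the number of fixed points, and to the entropy function up to $GL(d,\Z)$.

\medskip\noindent\textbf{Example 1.} The matrices
\[
A=\begin{pmatrix}0&1&0\\0&0&1\\1&-11&7\end{pmatrix},\qquad
A'=\begin{pmatrix}0&1&0\\-1&0&2\\-3&-5&7\end{pmatrix}
\]
come from \cite[Example 2b]{KKS}. Both have characteristic polynomial $x^3-7x^2+11x-1$. The pairs $(A,A-2\,\Id)$ and $(A',A'-2\,\Id)$ generate Cartan actions of $\Z^2$, each of which is a finite-to-one algebraic factor of the other. Their fixed points form the kernels of $A-\Id$ and $A'-\Id$ modulo $2$, which have $2$ and $4$ elements. So these weakly isomorphic actions are not Kakutani equivalent. In the same way, the three weakly isomorphic maximal Cartan actions of \cite[Example 3b]{KKS}, which correspond to the three ideal classes of a cubic field, lie in three different Kakutani classes.

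\medskip\noindent\textbf{Example 2.} Let $\al$ be mixing. By Lemma~\ref{l:kron}(a) its entropy function $\sum_\chi(\dim V_\chi)\max(\chi,0)$ is a norm on $\R^d$. The volume of the unit ball of this norm is unchanged by $GL(d,\Z)$, and it is divided by $k$ when $\al$ is restricted to a subgroup of index $k$. Hence the restrictions of $\al$ to subgroups of different finite indices are never Kakutani equivalent. By contrast, all nonzero powers of a single ergodic toral automorphism are Kakutani equivalent.

\medskip\noindent\textbf{Example 3.} Condition \cR\ cannot be replaced by ergodicity. Let $A$ be a hyperbolic automorphism of $\T^2$. The automorphisms $S=A^2$ and $S'=A\times A$ are Bernoulli with the same entropy, hence measurably isomorphic. So the $\Z^2$--actions $S^{n_1}\times S^{n_2}$ on $\T^4$ and $S'^{n_1}\times S'^{n_2}$ on $\T^8$ are measurably isomorphic. Both are faithful, ergodic and diagonalizable, and they act on tori of different dimensions. Tameness cannot be omitted either, since the two actions of Example~1 are orbit equivalent by \cite{OW}.

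\end{document}
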